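# Mass Generation in Two Dimensional Fermionic Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two dimensional lattice chiral Gross–Neveu model, with $N\ge2$ flavours and no bare mass, is shown to have a mass gap in all flavour non-singlet sectors at every coupling $g>0$. The gap is deduced from an abstract estimate. In any two dimensional $SU(2)$ invariant spin system with smooth nearest neighbour interactions, charged correlations decay exponentially at every temperature, uniformly in the boundary conditions and with no ferromagnetic hypothesis.

## Table of Contents

- §I Introduction
- §II The Models and the Main Estimates
- §III The Stiffness
- §IV From a Power Law to Exponential Decay
- §V Proof of the Fermionic Estimates
- Appendix A: Bounded Auxiliary Fields
- Appendix B: Reflection Positivity
- References
- Notation

# I. Introduction

A lattice model of fermions is specified by an even element $\mathcal A$ of a Grassmann algebra. Its correlation functions are
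$$\langle P\rangle=\tfrac1Z\int P\,e^{\mathcal A}\qquad\text{where}\qquad Z=\int e^{\mathcal A}$$
Suppose that $\mathcal A$ is a massless quadratic form plus $g$ times a quartic term. Feldman, Knörrer and Trubowitz [FKT, Theorem II.28] showed that the expansion for one renormalization group step converges as long as the effective interaction is small. An attractive quartic term grows from step to step, and this hypothesis is expected to fail after about $1/g$ steps. The Fermi liquid construction [FKTf] prevents the growth by an asymmetry of the Fermi curve. When the growth does occur, the fermions are predicted to acquire a mass of order $e^{-c/g}$, which is invisible at every order in $g$. This is the gap of BCS theory and, in one space dimension, the mass predicted in [GN, LE].

We prove that such a mass is generated in two space–time dimensions. For the chiral Gross–Neveu model with $N\ge 2$ staggered flavours, all non-singlet correlations decay exponentially for every $g>0$ (Theorem II.2). For small $g$ the rate is at least $\exp\big(-\frac{C}{g}\log\frac1g\big)$. Theorem II.4 is a companion result for spin $\frac12$ fermions with a pairing interaction.

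The constructions [GK, FMRS] of the Gross–Neveu model keep the effective coupling small by means of a bare mass or an infrared cutoff. The closest earlier theorem known to us is that of Kopper, Magnen and Rivasseau [KMR]. They prove mass generation in a cutoff model with discrete chiral symmetry, when $N$ is large depending on the coupling. The chiral model has been studied by the $1/N$ expansion [W] and by the Bethe ansatz [AL]. Here $N$ is fixed, $g$ is arbitrarily small, and integrability is not used.

We write the interaction as an average over matrices attached to the edges of the lattice. The fermionic determinant is nonnegative, which we exploit in the spirit of [VW], and it is gauge invariant. The weight of the matrices is not gauge invariant. On each gauge orbit it defines a classical spin system with values in $SU(2)$, at inverse temperature of order $1/g$, whose couplings may be arbitrarily frustrated. Theorem II.6 gives exponential decay for all such systems.

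For spin systems with a continuous symmetry, the classical arguments [MW, DS, MS, Pf] give absence of order and power law upper bounds. Exponential decay in the non-abelian case was predicted by Polyakov [P], and was proved for sufficiently many components, depending on the temperature, in [K]. Theorem II.6 includes the ferromagnetic $O(n)$ models with $n\ge3$. We have not surveyed the most recent work on that special case and claim no priority for it. The application to fermions requires uniformity over frustrated couplings, where correlation inequalities are not available.

In §II we state the results. In §III we show that the stiffness of a square, a variant of the helicity modulus of [FBJ], drops by a definite amount when the square is enlarged. This is a non-perturbative form of Polyakov's one loop calculation, and it yields decay with a large power. In §IV the power law is improved to exponential decay by iterating a local Ward identity of the kind used in [AS]. The fermionic theorems are proven in §V. A notation table follows the references.

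# II. The Models and the Main Estimates

Distances are measured in the supremum norm. The letters $C,c$ denote positive absolute constants, unless a dependence is indicated.

## II.1 Lattice Fermions

Let $\Lambda=(\mathbb Z/\ell\mathbb Z)^2$ with $\ell\ge4$ even, and write $x+\mu$ for the neighbour of $x$ in direction $\mu\in\{1,2\}$. The Grassmann generators are $\psi_{x,a},\bar\psi_{x,a}$, with $x\in\Lambda$ and $1\le a\le N$. The integral extracts the coefficient of $\prod\bar\psi_{x,a}\psi_{x,a}$. Set $\bar\psi_x\psi_y=\sum_a\bar\psi_{x,a}\psi_{y,a}$. The norm $\|P\|$ of a polynomial is the sum of the absolute values of its coefficients.

**Definition II.1** Let $\eta_1(x)=1$ and $\eta_2(x)=(-1)^{x_1}$, except that the sign of $\eta_\mu(x)$ is reversed when $x_\mu=\ell-1$. The lattice chiral Gross–Neveu model has the action
$$\mathcal A=\sum_{x,\mu}\Big[\eta_\mu(x)\big(\bar\psi_x\psi_{x+\mu}-\bar\psi_{x+\mu}\psi_x\big)+g\,(\bar\psi_x\psi_x)(\bar\psi_{x+\mu}\psi_{x+\mu})\Big]$$

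The quadratic part is the massless staggered Dirac operator with antiperiodic boundary conditions. The model is also called the lattice Nambu–Jona-Lasinio or $U(N)$ Thirring model. It is invariant under the flavour group $U(N)$. It is also invariant under multiplication of both $\psi_x$ and $\bar\psi_x$ by $\exp\big(i\theta(-1)^{x_1+x_2}\big)$, and this chiral symmetry forbids a mass term. We call a polynomial *non-singlet* if its average over $SU(N)$ vanishes.

**Theorem II.2** *Let $N\ge2$ and $g>0$. Then $Z>0$. There is a constant $C_N$ such that, with*
$$m(g)=\exp\Big(-C_N\big(1+\tfrac1g\big)\log\big(2+\tfrac1g\big)\Big)$$
*the following holds. Let $P,P'$ be polynomials in the fields of two squares of side at most $r$ that are a distance $d$ apart. If $P$ is non-singlet, then, uniformly in $\ell$,*
$$|\langle PP'\rangle|\le C(N,g,r)\,\|P\|\,\|P'\|\,e^{-m(g)d}$$
*In particular $|\langle\psi_{x,a}\bar\psi_{y,b}\rangle|\le C(N,g)\,e^{-m(g)|x-y|}$.*

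**Remark II.3**

i) The proof also bounds all correlations uniformly in $\ell$. So infinite volume limits exist along subsequences, with the antiperiodic seams sent to infinity. By Appendix B they are reflection positive. Translation by two sites then defines a self-adjoint contraction $\mathcal T$ on the Osterwalder–Schrader Hilbert space. The spectral theorem and Theorem II.2 give $\|\mathcal T\|\le e^{-2m(g)}$ on the orthogonal complement of the $SU(N)$ invariant vectors.

ii) Both restrictions are expected to be necessary. For $N=1$ and small $g$ the model should be massless, and for $N\ge2$ the singlet sector should contain a massless boson [W].

iii) The exponent in $m(g)$ exceeds the predicted one by a logarithm. We do not construct the continuum limit.

For the second model take $N=2$, regard the flavour as spin, and set $\Delta_x=\psi_{x\downarrow}\psi_{x\uparrow}$ and $\bar\Delta_x=\bar\psi_{x\uparrow}\bar\psi_{x\downarrow}$.

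**Theorem II.4** *Let $t_{xy}$ be any real matrix that vanishes unless $x,y$ are equal or are nearest neighbours. Let $g>0$ and*
$$\mathcal A=\sum_{x,y}t_{xy}\,\bar\psi_x\psi_y+g\sum_{x\ne y}t_{xy}^2\,\bar\Delta_x\Delta_y$$
*If $Z\neq0$, then $\langle\bar\Delta_y\Delta_x\rangle\ge0$ and*
$$|\langle\bar\psi_{y,a}\psi_{x,b}\rangle|\le C\,e^{-m(g)|x-y|}\,\langle\bar\Delta_y\Delta_x\rangle^{1/2}$$

This includes nonrelativistic fermions on a chain, in discrete imaginary time, at any chemical potential. It says that every attraction of this form gives pairs a strictly positive binding energy.

## II.2 Invariant Spin Systems

Let $G=SU(2)$. Identify its Lie algebra $\mathfrak g$ with $\mathbb R^3$ so that $[u,v]=u\times v$. Let $X$ be a compact metric space with a continuous action of $G$ and an invariant probability measure $d\sigma$.

**Definition II.5**

i) An *interaction of strength $\beta$* assigns to each edge $e=(x,x+\mu)$ of $\mathbb Z^2$ a continuous function $\Phi_e:X^2\to\mathbb R$ obeying $\Phi_e(\gamma\sigma,\gamma\sigma')=\Phi_e(\sigma,\sigma')$ for all $\gamma\in G$. We require that $a\mapsto\Phi_e(\sigma,e^a\sigma')$ be $C^3$ on $\{a\in\mathfrak g:|a|\le1\}$, and that its derivatives of orders one, two and three have norm at most $\beta$.

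ii) For a rectangle $Q\subset\mathbb Z^2$, let $|Q|$ be its width plus its height, and let $Q+d$ be the rectangle of sites within distance $d$ of $Q$. The operator $E_Q$ integrates the spins in the interior of $Q$ against the probability measure proportional to $\exp\big(-\sum_{e\subset Q}\Phi_e\big)\prod d\sigma_x$. All other spins are held fixed.

iii) A *charged observable in $Q$* is a bounded measurable function $O$ of the spins in $Q$, with values in a nontrivial irreducible unitary representation $\pi$ of $G$, such that $O(\gamma\sigma)=\pi(\gamma)O(\sigma)$. Its supremum norm is $\|O\|$.

If $O$ is charged, so is $E_QO$. If $Q\subset Q'$, then $E_{Q'}E_Q=E_{Q'}$.

**Theorem II.6** *Let $\beta\ge2$ and $m=\exp(-C\beta\log\beta)$. For every interaction of strength $\beta$, every charged observable $O$ in $Q$ and every integer $d\ge|Q|$,*
$$\|E_{Q+d}\,O\|\le2e^{-md}\,\|O\|$$

This Theorem is proven in §IV. The constant does not depend on $X$ or $\pi$. In the proof we may increase $\beta$, so we take it to be an integer larger than a suitable absolute constant.

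## II.3 Local Rotations

The *current* on the edge $e=(x,y)$ is $j_e(\sigma)=\nabla_a\Phi_e(\sigma_x,e^a\sigma_y)\big|_{a=0}$. It is a charged observable in the adjoint representation, with $\|j_e\|\le\beta$. A $G$–valued function $h$ on the sites acts by $(h\sigma)_x=h_x\sigma_x$, and
$$\Phi_e\big(h_x\sigma_x,\,e^ah_y\sigma_y\big)=\Phi_e\big(\sigma_x,\,h_x^{-1}e^ah_y\,\sigma_y\big)\tag{II.1}$$
The following Lemma uses Pfister's device [Pf] of comparing two opposite rotations.

**Lemma II.7** *Let $E$ be the expectation for a measure proportional to $e^{-S}\prod d\sigma_x$ on finitely many spins. Let $h_t=e^{tfT}$, with $f$ real valued and $T\in\mathfrak g$. Assume that $\varphi_\sigma(t)=S(h_t\sigma)$ has two bounded derivatives and that $\varphi_\sigma''(0)\le s$ for all $\sigma$. Set $Y(\sigma)=\varphi_\sigma'(0)$. Then*

*i) $E\big[\frac{d}{dt}O(h_t\sigma)|_{t=0}\big]=E[YO]$ whenever $O$ and this derivative are bounded. In particular $EY^2=E\varphi_\sigma''(0)$.*

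*ii) $Ee^{tY}\le e^{st^2/2}$ for all real $t$.*

*iii) $E\,O(h_{\pm1}\sigma)\le e^{s/2}(EO^2)^{1/2}$ for all $O\ge0$.*

**Proof:** The integral of $O(h_t\sigma)e^{-S(h_t\sigma)}$ is independent of $t$. This gives (i), and also $Ee^{\varphi(0)-\varphi(t)}=1$. By the group property, $\varphi''(t)\le s$ for all $t$. Hence $tY\le\varphi(0)-\varphi(-t)+st^2/2$, which gives (ii). By the Cauchy–Schwarz inequality
$$\big(E\,O(h_1\sigma)\big)^2\le EO^2\;Ee^{\varphi(1)-\varphi(0)}\le EO^2\;e^s\,Ee^{\varphi(0)-\varphi(-1)}=e^s\,EO^2$$
The same argument applies to $h_{-1}$. ∎

# III. The Stiffness

## III.1 The Free Energy of a Square

A *field* on the square $\{0,\dots,L\}^2$ is a function $a=(a_1,a_2)$ from $\{0,\dots,L-1\}^2$ to $\mathfrak g^2$. Set
$$\|a\|_L=L\max_x|a(x)|+L^2\max_{|x-x'|=1}|a(x)-a(x')|$$
$$H(\sigma,a)=\sum_{x,\mu}\Phi_{(x,x+\mu)}\big(\sigma_x,e^{a_\mu(x)}\sigma_{x+\mu}\big)\qquad\qquad j(a)=\sum_{x,\mu}a_\mu(x)\cdot j_{(x,x+\mu)}$$

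**Definition III.1** For boundary spins $\tau$, let $F(\tau,a)=-\log\int e^{-H(\sigma,a)}\prod d\sigma_x$, where the integral is over the interior spins. Primes denote derivatives with respect to $a$. The *stiffness* at scale $L$ is
$$K(L)=\sup F''(\tau,0)\big(\tfrac AL,\tfrac AL\big)$$
The supremum is over all constant unit vectors $A\in\mathfrak g^2$, all $\tau$ and all interactions of strength $\beta$.

Since $F''=EH''-\operatorname{Var}H'$, we have $K(L)\le\beta$.

**Lemma III.2** *Let $L\ge2$ and $B=C\beta\log L$, with $C$ sufficiently large. For $\|a\|_L\le1/B$ and $k=1,2,3$,*
$$\big|F^{(k)}(\tau,a)(b_1,\dots,b_k)\big|\le CB^k\prod_i\|b_i\|_L$$

**Proof:** Let $E$ be the expectation at $a=0$. Call a field $b$ *elementary* if its only nonzero component is $b_\mu=\frac1r\chi T_3$, where

- $T_3$ is a unit vector,
- $|\chi|\le\frac12$ and $\chi$ has Lipschitz constant at most $1/r$,
- $\chi$ is supported in a square of side $r\ge4$ whose concentric triple lies in the interior.

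For such a field, complete $T_3$ to an oriented orthonormal basis $T_1,T_2,T_3$. Set $f_1=\arcsin\chi$ and $h=e^{f_1T_1}$. Choose $f_2$ supported in the triple square, with Lipschitz constant $C/r$, and equal to $x_\mu/r+\text{const}$ within distance one of the support of $\chi$. Let $Y=j(\nabla f_2\,T_2)$, where $\nabla$ is the lattice gradient.

Lemma II.7 applies to both $f_1T_1$ and $f_2T_2$, with $s=C\beta$. Parts (ii) and (iii) show that the expectations of $e^{\pm Y(h\sigma)}$ and $e^{\pm Y(h^{-1}\sigma)}$ are at most $e^{C\beta}$. By (II.1), $j_e(h\sigma)=\operatorname{Ad}(h_x)j_e(\sigma)+O(\beta/r)$. Therefore
$$Y(h^{-1}\sigma)-Y(h\sigma)=2j\big(\sin f_1\,\nabla f_2\,T_3\big)+O(\beta)=2j(b)+O(\beta)$$
The Cauchy–Schwarz inequality gives $Ee^{|j(b)|}\le e^{C\beta}$, and Jensen's inequality gives $Ee^{|j(b)|/\beta}\le C$.

Now let $\|b\|_L\le1$. Use a Whitney partition of unity with at most $CL/r$ squares of each dyadic side $r\le L$. The piece of $b$ in a square of side $r$ is $Cr/L$ times a sum of six elementary fields. The remainder lies in a boundary layer of bounded width and contributes at most $C\beta$ to $|j(b)|$. The coefficients add up to at most $C\log L$. By convexity, $Ee^{4|j(b)|/B}\le C$.

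Finally, $H(\sigma,a)-H(\sigma,0)=j(a)+O(\beta\|a\|_L^2)$. So for $\|a\|_L\le1/B$, the Gibbs measure at $a$ has a density of $L^2(E)$ norm at most $C$. Furthermore $H'(\sigma,a)b=j(b)+O(\beta\|b\|_L)$, and $H''$ and $H'''$ are bounded by $C\beta$ with respect to $\|\cdot\|_L$. The first three derivatives of $F$ are sums of joint cumulants of these quantities. The claim follows from Hölder's inequality. ∎

## III.2 The Renormalization Step

Fix $L$ and $K>0$ with $K(L)\le K\le\beta$. Divide a square of side $L'=nL$ into $n^2$ cells of side $L$. Set $\varepsilon=B^3/n$, and assume that $\varepsilon$ is small.

Integrate out the interiors of the cells. In this subsection $\sigma$ denotes the remaining spins, of which those on the outer boundary are fixed. Their effective action is
$$S(\sigma,a)=\sum_{\text{cells }\square}F_\square(\sigma,a)$$
Let $E$ be the expectation for the weight $e^{-S(\sigma,0)}$.

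For a smooth map $\alpha:[0,1]^2\to\mathfrak g^2$ set $\hat\alpha(x)=\frac1{L'}\alpha(x/L')$. Let $\alpha_\square$ be the value of $\alpha(x/L')$ at the lower left corner of $\square$. Define
$$J_\sigma(\alpha)=S'(\sigma,0)\hat\alpha\qquad\qquad D_\sigma(\alpha,\alpha')=\frac1{n^2}\sum_\square\Big[K\alpha_\square\cdot\alpha'_\square-F_\square''(\sigma,0)\big(\tfrac{\alpha_\square}L,\tfrac{\alpha'_\square}L\big)\Big]$$
and write $D_\sigma(\alpha)=D_\sigma(\alpha,\alpha)$. Because $K(L)\le K$, the form $D_\sigma$ is positive semidefinite.

A smooth map $h:[0,1]^2\to G$, equal to the identity near the boundary, acts on $\sigma_x$ by $h(x/L')$. Set
$$\omega^h=h^{-1}\partial h\qquad\qquad\alpha^h=\operatorname{Ad}(h^{-1})\alpha$$

**Lemma III.3** *The following hold uniformly in $\sigma$. The implied constants, and the required smallness of $\varepsilon$, depend only on the $C^4$ norms of $f,h,\alpha$.*

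*i) For $f\in C_c^\infty((0,1)^2)$ and a unit vector $T$,*
$$\tfrac{d^2}{dt^2}S(e^{tfT}\sigma,0)\big|_{t=0}=K\int|\partial f|^2-D_\sigma(\partial f\,T)+O(\varepsilon)$$

*ii) If $n\le L$, then*
$$J_{h\sigma}(\alpha)=J_\sigma(\alpha^h)+K\int\omega^h\cdot\alpha^h-D_\sigma(\omega^h,\alpha^h)+O(\varepsilon)\tag{III.1}$$
$$D_{h\sigma}(\alpha)=D_\sigma(\alpha^h)+O(\varepsilon)\tag{III.2}$$

**Proof:** On each cell, $\|\hat\alpha\|_L=O(n^{-1})$ and $\|\hat\alpha-\alpha_\square/L'\|_L=O(n^{-2})$. Lemma III.2 and a Riemann sum give
$$S''(\sigma,0)(\hat\alpha,\hat\alpha')=K\int\alpha\cdot\alpha'-D_\sigma(\alpha,\alpha')+O(\varepsilon)\tag{III.3}$$
By (II.1) and a change of variables in the interior of each cell,
$$S(h\sigma,a)=S(\sigma,b)\qquad\text{if}\qquad e^{b_\mu(x)}=h_x^{-1}e^{a_\mu(x)}h_{x+\mu}$$

i) Here $b=t\,\nabla f\,T$. On each cell $\nabla f$ differs from $(\partial f)_\square/L'$ by $O(n^{-2})$ in norm. So the derivation of (III.3) applies.

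ii) For $a=s\hat\alpha$,
$$b(s)=\widehat{\omega^h}+s\,\widehat{\alpha^h}+L'^{-2}\rho(s,x/L')$$
where $\rho$ and its first two $s$–derivatives are bounded in $C^1$. On each cell, the last term and its $s$–derivatives have norm $O(L/L'^2)=O(n^{-3})$. Differentiate $S(h\sigma,s\hat\alpha)=S(\sigma,b(s))$ at $s=0$ and expand about the zero field. By Lemma III.2 the error is $O(B^3n^{-3})$ per cell. Thus
$$S'(h\sigma,0)\hat\alpha=S'(\sigma,0)\widehat{\alpha^h}+S''(\sigma,0)\big(\widehat{\omega^h},\widehat{\alpha^h}\big)+O(\varepsilon)$$
$$S''(h\sigma,0)(\hat\alpha,\hat\alpha)=S''(\sigma,0)\big(\widehat{\alpha^h},\widehat{\alpha^h}\big)+O(\varepsilon)$$
Now use (III.3) and $|\alpha^h|=|\alpha|$. ∎

The next Proposition is the central step. If the stiffness did not decrease, the total current would be almost deterministic. But an alternating sum of its values at four rotated configurations is a nonzero constant, because the rotations do not commute.

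**Proposition III.4** *Let $K>0$, $K(L)\le K\le\beta$ and $k=\min\{K,1\}$. If $CB^3/k\le n\le L$, then*
$$K(nL)\le K-ck^2$$

**Proof:** Fix the interaction, the outer boundary condition $\tau$ and a unit vector $A=(A_1,A_2)$. For the free energy $F$ of the large square, differentiation of $-\log\int e^{-S(\sigma,a)}$ gives the exact identity
$$\delta:=K-F''(\tau,0)\big(\tfrac A{L'},\tfrac A{L'}\big)=E\,D_\sigma(A)+\operatorname{Var}J_\sigma(A)\tag{III.4}$$
Both terms on the right are nonnegative. We must show that $\delta\ge ck^2$. By hypothesis, $\varepsilon/k$ is as small as we please.

*Choice of the rotations.* We may assume that $|A_1|\ge|A_2|$. Set $T_3=A_1/|A_1|$, choose a unit vector $T_2$ perpendicular to both $A_1$ and $A_2$, and set $T_1=T_2\times T_3$.

Fix, once and for all, $\phi_1,\phi_2\in C_c^\infty((0,1)^2)$ with $\int|\partial\phi_i|^2\le1$. We require that $0\le\phi_1\le1$, that $\phi_1\not\equiv0$, and that $\partial\phi_2=(c_0,0)$ on the support of $\phi_1$, with $c_0>0$. Set
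$$f_i=\sqrt{k/K}\,\phi_i\qquad\qquad h_{pq}=e^{pf_1T_1}e^{qf_2T_2}\qquad p,q=\pm1$$

For $v\perp T_2$, the vector $\sum_pp\operatorname{Ad}(e^{-pf_1T_1})v=-2\sin f_1\;T_1\times v$ is parallel to $T_2$. It is therefore fixed by $\operatorname{Ad}(e^{-qf_2T_2})$. Consequently
$$\sum_{p,q}pq\,A^{h_{pq}}=0\tag{III.5}$$
On the other hand, $\omega^h\cdot A^h=(\partial h\,h^{-1})\cdot A$, and
$$\partial h_{pq}\,h_{pq}^{-1}=p\,\partial f_1\,T_1+q\,\partial f_2\,\big(\cos f_1\,T_2+p\sin f_1\,T_3\big)$$
Hence, for an absolute constant $c_1>0$,
$$K\sum_{p,q}pq\int\omega^{h_{pq}}\cdot A^{h_{pq}}=4K|A_1|\int\sin f_1\;\partial_1f_2\ \ge\ c_1k\tag{III.6}$$

*Choice of the configuration.* By Lemma III.3.i, Lemma II.7 applies to $f_iT_i$ with $s=2k\le2$. Part (i) gives $E\varphi''_\sigma(0)\ge0$, and so
$$E\,D_\sigma(\partial f_i\,T_i)\le2k\tag{III.7}$$
Part (iii) shows that, for any event $\mathcal B$,
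$$\operatorname{Prob}\big(e^{\pm f_iT_i}\sigma\in\mathcal B\big)\le e\operatorname{Prob}(\mathcal B)^{1/2}\qquad\qquad\operatorname{Prob}\big(h_{pq}\sigma\in\mathcal B\big)\le5\operatorname{Prob}(\mathcal B)^{1/4}$$
Let $\mathcal B$ be the event that at least one of the inequalities
$$|J_\sigma(A)-EJ_\sigma(A)|^2\le C_1\delta\qquad D_\sigma(A)\le C_1\delta\qquad D_\sigma(\partial f_i\,T_i)\le C_1k\quad(i=1,2)$$
fails. By (III.4), (III.7) and Markov's inequality, $\operatorname{Prob}(\mathcal B)\le6/C_1$. So, for a large absolute constant $C_1$, there is a configuration $\sigma$ such that none of $\sigma$, $e^{\pm f_2T_2}\sigma$, $h_{pq}\sigma$ lies in $\mathcal B$.

*Conclusion.* For this $\sigma$, (III.2) gives $D_\sigma(A^{h_{pq}})\le C(\delta+\varepsilon)$. Furthermore
$$\omega^{h_{pq}}=p\operatorname{Ad}\big(e^{-qf_2T_2}\big)\partial f_1\,T_1+q\,\partial f_2\,T_2$$
so (III.2) with $h=e^{qf_2T_2}$, together with the triangle inequality for $D_\sigma^{1/2}$, gives $D_\sigma(\omega^{h_{pq}})\le Ck$.

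Take $\alpha=A$ and $h=h_{pq}$ in (III.1), multiply by $pq$ and sum. The left hand side is $O(\sqrt\delta)$, because $\sum pq=0$. The first term on the right hand side cancels by (III.5). By (III.6) and the Cauchy–Schwarz inequality for $D_\sigma$,
$$c_1k\le C\sqrt\delta+C\sqrt{k(\delta+\varepsilon)}+C\varepsilon$$
Since $k\le1$ and $\varepsilon/k$ is small, $\delta\ge ck^2$. ∎

## III.3 Decay with a Large Power

**Corollary III.5** *There is an integer $r$, with $\beta\le r\le\exp(C\beta\log\beta)$, such that*
$$\|E_{[-r,r]^2}\,O\|\le r^{-8}\|O\|$$
*for all interactions of strength $\beta$ and all charged observables $O$ in $[-1,1]^2$.*

**Proof:** Let $K_*\in(0,1)$ be an absolute constant, to be chosen below, and let $n=\beta^8$. On the scales $L=n^i$ with $1\le i\le C\beta/K_*^2$, we have $B^3\le CK_*^{-6}\beta^6\log^3\beta$. For large $\beta$ this is much smaller than $K_*n$. Start from $K(n)\le\beta$ and apply Proposition III.4 repeatedly. Each step lowers the bound by at least $cK_*^2$, until it falls below $K_*$. So there is an $L_*\le\exp(C\beta\log\beta)$ with $K(L_*)\le K_*$.

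Let $R$ be a multiple of $r_0=nL_*$, and let $O$ be charged in $[-R,R]^2$. Divide $[-2R,2R]^2$ into cells of side $L_*$. Integrating out their interiors replaces $O$ by a charged function, of no larger norm, of the remaining spins in $[-R,R]^2$. Fix $f\in C_c^\infty((0,1)^2)$ equal to one on $[\frac14,\frac34]^2$. By Lemma III.3.i with $K=K_*$, and Lemma II.7.i,
$$|\pi(T)EO|=|E[YO]|\le C\sqrt{K_*}\,\|O\|$$
for all unit vectors $T$. In a nontrivial irreducible representation, $\sum_i|\pi(T_i)v|^2\ge\frac34|v|^2$. We may therefore fix $K_*$ so that
$$\|E_{[-2R,2R]^2}\,O\|\le2^{-16}\|O\|$$
Let $i$ be minimal with $2^i\ge r_0$. Apply the last bound $i$ times, starting at $R=r_0$, and set $r=2^ir_0$. Then $r\le2r_0^2$ and $2^{-16i}\le r^{-8}$. ∎

# IV. From a Power Law to Exponential Decay

Let $O$ be a charged observable in $Q$, in the representation of spin $s$. For $v\in\mathfrak g$ set
$$v*O=-\tfrac1{s(s+1)}\,\pi(v)O$$
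Then $|v*O|\le|v|\,|O|$. If $v$ is a charged observable in the adjoint representation, then $v*O$ is charged.

Let $w\ge1$. Apply Lemma II.7.i with $f$ the characteristic function of $Q+w$ and $T=T_i$. Multiply by $\pi(T_i)$ and use $\sum_i\pi(T_i)^2=-s(s+1)$. This yields the Ward identity
$$E_{Q'}O=\sum_e\pm E_{Q'}\big[j_e*O\big]\qquad\text{for all }Q'\supset Q+(w+1)\tag{IV.1}$$
The sum is over the edges that leave $Q+w$. There are at most $12w(1+|Q|)$ of them.

**Definition IV.1** Property $\mathcal P(L,\kappa)$ holds if, for every rectangle $Q$ and every charged observable $O$ in $Q$, there are charged observables $O_R$ in rectangles $R$, with $Q\subset R\subset Q+L$ and in the same representation as $O$, such that
$$E_{Q+L}\Big[O-\sum_RO_R\Big]=0\qquad\qquad\sum_Re^{\kappa|R|}\|O_R\|\le L^{-5}(1+|Q|)\,e^{\kappa|Q|}\|O\|$$
We call $e^{\kappa|Q|}\|O\|$ the *weight* of $O$, and the replacement of $O$ by $\sum O_R$ an *expansion*.

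**Lemma IV.2** *Let $L_0=2r+2$, with $r$ as in Corollary III.5. Then $\mathcal P(L_0,1/L_0)$ holds.*

**Proof:** Use (IV.1) with $w=r+1$ and $Q'=R=Q+L_0$. The square $Q_e$ of radius $r$ about the initial point of $e$ lies in $R$ and is disjoint from $Q$. So we may replace $j_e$ by $E_{Q_e}j_e$, which has norm at most $\beta r^{-8}$. The resulting observable in $R$ has weight at most
$$12e^4(r+1)\,\beta r^{-8}\,(1+|Q|)\,e^{|Q|/L_0}\|O\|$$
This suffices, since $r\ge\beta$ is large. ∎

**Lemma IV.3** *Let $L\ge L_0$ and $\frac1{2L_0}\le\kappa\le\frac1{L_0}$. Set $\kappa'=\kappa(1-L^{-1/2})$. Then $\mathcal P(L,\kappa)$ implies $\mathcal P(4L^3,\kappa')$.*

**Proof:** Use (IV.1) with $w=L^2$ and $Q'=Q+4L^3$. Fix $e$, and regard $j_e$ as an observable in the rectangle formed by the endpoints of $e$. Its weight is at most $3\beta$.

Expand $j_e$, expand the resulting terms, and continue for $3L^2$ rounds, subject to one rule. A term $v_R$ is *stopped*, and is not expanded further, if $R+L$ meets $Q$.

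All rectangles that occur lie in $Q'$ and have $|R|\le1+12L^3$. So each expansion multiplies the weight by at most $L^{-5}(2+12L^3)\le e^{-1}$. When a term in $R$ is expanded, $O$ does not depend on the spins in $R+L$ and may be taken out of $E_{R+L}$. Therefore
$$E_{Q'}[j_e*O]=\sum E_{Q'}[v_R*O]$$
where the sum is over the final terms. The observable $v_R*O$ is charged in the smallest rectangle $\hat R$ that contains $Q\cup R$. We now bound the weights of these observables, computed with $\kappa'$.

For a stopped term, $|\hat R|\le|Q|+|R|+2L$. Since $R$ contains $e$, also $|R|\ge w-L\ge L^2/2$. As $\kappa L\ge\frac12$,
$$e^{\kappa'|\hat R|}\le e^{\kappa'|Q|}\,e^{\kappa|R|}\,e^{2\kappa L-\kappa L^{3/2}/2}\le e^{\kappa'|Q|}\,e^{\kappa|R|}\,e^{-\sqrt L/8}$$
The stopped terms have $\sum e^{\kappa|R|}\|v_R\|\le3\beta$.

The other terms have been through $3L^2$ expansions, so for them $\sum e^{\kappa|R|}\|v_R\|\le3\beta e^{-3L^2}$. They obey $|\hat R|\le|Q|+|R|+2L^2$.

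After summing over $e$, the total weight is at most
$$36\beta L^2\big(e^{-\sqrt L/8}+e^{-L^2}\big)\,(1+|Q|)\,e^{\kappa'|Q|}\|O\|$$
Since $L\ge\beta$ is large, the prefactor is at most $(4L^3)^{-5}$. ∎

**Proof of Theorem II.6:** Set $L_{i+1}=4L_i^3$. As $\prod_i(1-L_i^{-1/2})\ge\frac12$, the two Lemmas give $\mathcal P(L_i,\kappa_i)$ for all $i$, with $\kappa_i\ge1/(2L_0)$. We prove the Theorem with $m=1/(4L_0)$. For $d<2L_0$ the bound is trivial.

Otherwise, let $L=L_i$ be the largest scale with $L\le d/2$. Then $d<8L^3$. Expand $O$ repeatedly, now stopping a term $O_R$ when $R+L\not\subset Q+d$. All rectangles that occur have $|R|\le|Q|+4d\le5d$. So each expansion multiplies the weight by at most $L^{-5}(1+40L^3)\le\frac12$, and the terms that have not been stopped tend to zero as the number of rounds increases.

The stopped terms have total weight at most $e^{\kappa_i|Q|}\|O\|$. Each of them has $|R|\ge|Q|+d-L\ge|Q|+d/2$. Hence
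$$\|E_{Q+d}\,O\|\le e^{-\kappa_id/2}\|O\|\le e^{-md}\|O\|$$
∎

# V. Proof of the Fermionic Estimates

## V.1 Proof of Theorem II.2

Attach a complex $N\times N$ matrix $u_e$ to each edge $e=(x,y)$, $y=x+\mu$. Define the matrix $M(u)$ by
$$\bar\psi M(u)\psi=\sum_e\eta_\mu(x)\big(\bar\psi_xu_e\psi_y-\bar\psi_yu_e^*\psi_x\big)$$
Let $\mathbb E$ be the expectation for independent $u_e$ with the density $\rho$ of Lemma A.1. Then
$$e^{\mathcal A}=\mathbb E\,e^{\bar\psi M(u)\psi}\tag{V.1}$$
By Lemma B.1, $Z>0$.

**Lemma V.1** *For every monomial $\mathfrak m$ of degree $k$,*
$$\mathbb E\,\Big|\int\mathfrak m\,e^{\bar\psi M(u)\psi}\Big|\le C(N,g)^k\,Z$$

**Proof:** The matrix $M$ is anti-Hermitian and only connects sites of opposite parity. For a set $Y$ of indices $(x,a)$, let $n_Y=\prod_{i\in Y}\bar\psi_i\psi_i$, and let $p_Y(u)=\int n_Y\,e^{\bar\psi M\psi}$. This is the principal minor of $M$ on the complement of $Y$. It equals the squared modulus of the determinant of the remaining even–odd block, and vanishes if that block is not square.

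Let $I$ and $J$ index the factors $\bar\psi$ and $\psi$ of $\mathfrak m$. The integral of $\mathfrak m\,e^{\bar\psi M\psi}$ is zero or, up to a sign, the minor of $M$ with the rows $I$ and the columns $J$ deleted. This minor factors into the determinants of two blocks. Its modulus is therefore $(p_Yp_{Y'})^{1/2}$, where $Y=I_{\rm even}\cup J_{\rm odd}$ and $Y'=J_{\rm even}\cup I_{\rm odd}$. By the Cauchy–Schwarz inequality and (V.1), the expectation is at most $Z\langle n_Y\rangle^{1/2}\langle n_{Y'}\rangle^{1/2}$. Now apply Lemma B.1.iii. ∎

In particular, all correlations are bounded uniformly in $\ell$. So we may assume that $d\ge2r+2$.

The copies of $SU(2)$ that act on two consecutive flavours generate $SU(N)$. Hence every non-singlet polynomial is a sum of polynomials, each of which has zero average over one of these copies. The polynomials on a square of side $r$ form a finite dimensional space. At the cost of a factor $C(N,r)$, we may therefore assume that $P$ is one component of a nontrivial irreducible multiplet of one such copy $G$.

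For $\gamma\in G^\Lambda$ set $u_e^\gamma=\gamma_xu_e\gamma_y^{-1}$. Lebesgue measure is invariant under this map. Thus, for any bounded function $W$,
$$\mathbb E\,W=\int du\;z(u)\,E^u\big[W(u^\gamma)\big]\qquad\text{where}\qquad z(u)=\int\prod_e\rho(u^\gamma_e)\prod_xd\gamma_x\tag{V.2}$$
Here $E^u$ is the Gibbs expectation for the spins $\gamma_x\in X=G$ with
$$\Phi_e(\gamma_x,\gamma_y)=-\log\rho\big(\gamma_xu_e\gamma_y^{-1}\big)$$
and $G$ acts by left multiplication. By Lemma A.1, whenever $z(u)\ne0$ this is an interaction of strength $\beta=C_N(1+1/g)$.

Let $\mathfrak m$ and $\mathfrak m'$ run over the monomials on the two squares, and set $I_{\mathfrak m\mathfrak m'}(u)=\int\mathfrak m\mathfrak m'e^{\bar\psi M(u)\psi}$. The substitution $\psi_x\to\gamma_x\psi_x$, $\bar\psi_x\to\bar\psi_x\gamma_x^{-1}$ has Jacobian one and acts unitarily on the span of the monomials. So the Euclidean norm $|I(u)|$ is invariant under $u\to u^\gamma$, and
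$$\int PP'e^{\bar\psi M(u^\gamma)\psi}=\sum_{\mathfrak m,\mathfrak m'}c_{\mathfrak m}(\gamma)\,c'_{\mathfrak m'}(\gamma)\,I_{\mathfrak m\mathfrak m'}(u)$$
where $c_{\mathfrak m}$ and $c'_{\mathfrak m'}$ are the coefficients of $P$ and $P'$ after the substitution.

Each $c_{\mathfrak m}$ is a component of a charged observable in the first square $Q$. Each $c'_{\mathfrak m'}$ depends only on the spins in the second square. The rectangle $Q+(d-1)$ embeds in the torus and misses the second square. Conditioning on the spins outside its interior and applying Theorem II.6,
$$\big|E^u[c_{\mathfrak m}c'_{\mathfrak m'}]\big|\le C(N,r)\,\|P\|\,\|P'\|\,e^{-m(g)d}$$
uniformly in $u$. Since $|I(u)|$ is invariant, (V.2) gives $\int du\,z(u)|I(u)|=\mathbb E|I(u)|$. Consequently
$$Z\,|\langle PP'\rangle|\le C(N,r)\,\|P\|\,\|P'\|\,e^{-m(g)d}\;\mathbb E|I(u)|\tag{V.3}$$
Lemma V.1 completes the proof. ∎

## V.2 Proof of Theorem II.4

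Give $u\in SU(2)$ the density proportional to $e^{b\operatorname{tr}u}$ with respect to Haar measure. Then $\mathbb Eu=\lambda(b)\mathbb 1$, where $\lambda$ is continuous, $\lambda(0)=0$ and $1-\lambda(b)\le C/b$. Choose $b\le C(1+1/g)$ such that $\lambda=(1+g)^{-1/2}$. For $x\ne y$ we have $(\bar\psi_xu\psi_y)^2=2\bar\Delta_x\Delta_y$, so that
$$\mathbb E\exp\big(\tfrac t\lambda\bar\psi_xu\psi_y\big)=1+t\,\bar\psi_x\psi_y+(1+g)t^2\bar\Delta_x\Delta_y=\exp\big(t\,\bar\psi_x\psi_y+gt^2\bar\Delta_x\Delta_y\big)$$
With one independent $u_{xy}$ for each ordered pair of neighbours, we again obtain (V.1). The orbit measures in (V.2) have strength $C(1+1/g)$. So (V.3) holds for $P=\bar\psi_{y,a}$ and $P'=\psi_{x,b}$, where $I(u)$ is now the $2\times2$ matrix with entries $\int\bar\psi_{y,a'}\psi_{x,b'}e^{\bar\psi M(u)\psi}$.

Every $2\times2$ block of $M(u)$ is a quaternion, that is, a real multiple of an element of $SU(2)$. Such matrices have nonnegative determinant, and their inverses are of the same form. The squared Euclidean norm of a quaternion is twice its determinant. For invertible $M$ it follows that
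$$p(u):=\int\bar\Delta_y\Delta_x\,e^{\bar\psi M\psi}=\det M\,\det\big((M^{-1})_{xy}\big)\ge0\qquad\qquad|I(u)|^2=2\,p(u)\det M$$
The inequality $p\ge0$ and the formula for $|I|^2$ extend to all $M$ by continuity. The Cauchy–Schwarz inequality now gives $\mathbb E|I(u)|\le\sqrt2\,Z\,\langle\bar\Delta_y\Delta_x\rangle^{1/2}$. ∎

# Appendix A: Bounded Auxiliary Fields

Let $W$ be an $N\times N$ matrix of independent standard complex Gaussian variables, and set $u=1+\sqrt g\,W$. For $\eta=\pm1$, the Gaussian average of $\exp\eta\big(\bar\psi_xu\psi_y-\bar\psi_yu^*\psi_x\big)$ is
$$\exp\Big(\eta(\bar\psi_x\psi_y-\bar\psi_y\psi_x)-g\sum_{a,b}\bar\psi_{x,a}\psi_{y,b}\bar\psi_{y,b}\psi_{x,a}\Big)$$
The quartic term equals $g(\bar\psi_x\psi_x)(\bar\psi_y\psi_y)$. So (V.1) holds for Gaussian matrices. Only the moments of degree at most $2N$ enter, and this allows us to remove the large fields. Below, $|u|$ is the Hilbert–Schmidt norm.

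**Lemma A.1** *There is a probability density $\rho(u)$, positive on a ball $|u|\le R$ and zero outside it, with the following properties.*

*i) It has the same moments of degree at most $2N$ as $1+\sqrt g\,W$.*

*ii) It is invariant under conjugation by $U(N)$.*

*iii) For $|u|\le R$, the function $-\log\rho(\gamma u\gamma'^{-1})$ on $G\times G$ has strength at most $C_N(1+1/g)$.*

**Proof:** Let $r_0\ge1$, $R=2\sqrt N+r_0\sqrt g$ and $r=r_0+\sqrt{N/g}$. The set $\Omega=\{W:|u|\le R\}$ contains $\{|W|\le r\}$ and is contained in $\{|W|\le3r\}$. There is a unique real polynomial $p(W)$ of degree at most $2N$ such that
$$\int_\Omega p\,q\;e^{-|W|^2}dW=\int_{\Omega^c}q\;e^{-|W|^2}dW$$
for all polynomials $q$ of degree at most $2N$. By uniqueness, $p$ is conjugation invariant.

The Gram matrix on the left is bounded below, since $\Omega$ contains the unit ball. So the coefficients of $p$ are at most $C_Ne^{-r^2/2}$. Choose $r_0=r_0(N)$ so large that, on $|W|\le3r$, we have $|p|\le\frac12$ and the derivatives of $p$ of order $k=1,2,3$ are at most $r^{-k}$.

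Let $\rho$ be the Gaussian density of $u$ multiplied by $1_\Omega\,(1+p)$. Then (i) and (ii) hold. The norm $|u|$ is constant on the orbit $\gamma u\gamma'^{-1}$, and along this orbit
$$-\log\rho=\text{const}-\tfrac2g\operatorname{Re}\operatorname{tr}(\gamma u\gamma'^{-1})-\log(1+p)$$
The derivatives of the trace term are at most $C_NR/g\le C_N(1+1/g)$. Those of $W$ are at most $CR/\sqrt g\le Cr$, so those of $\log(1+p)$ are at most $C_N$. ∎

# Appendix B: Reflection Positivity

The material of this Appendix is standard; see [OS, SS]. We use the chessboard estimate of [FILS] in the following form. Let $\omega$ be a real multilinear functional of one vector $F_x$ for each site of $\Lambda$. Assume that $\omega$ is translation invariant, and that it is invariant and positive for every reflection in a pair of lines that bisect edges. Then
$$\Big|\omega\Big(\prod_xF_x\Big)\Big|\le\prod_x\omega\big(F_x\text{ placed at every site}\big)^{1/\ell^2}$$

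**Lemma B.1** *For the model of Definition II.1,*

*i) $Z\ge g^{N\ell^2/2}$.*

*ii) The functional $\langle\,\cdot\,\rangle$ is reflection positive.*

*iii) $|\langle n_Y\rangle|\le C(N,g)^{\#Y}$ for every set $Y$ of indices.*

**Proof:**

i) In the Gaussian representation, $Z$ is the mean of the squared modulus of the determinant of the even–odd block of $M(u)$. For each edge, this determinant involves either $W_e$ or $\overline W_e$, but not both. Its distinct monomials are therefore orthogonal. Fix a perfect matching of $\Lambda$. The product of the diagonal entries over the edges of this matching has coefficient $\pm g^{N\ell^2/4}$.

ii) Let $\theta(x_1,x_2)=(\ell-1-x_1,x_2)$ and $\Lambda_+=\{0\le x_1<\ell/2\}$. Let $\Theta$ be the antilinear, order reversing map with $\Theta\psi_{x,a}=\bar\psi_{\theta x,a}$ and $\Theta\bar\psi_{x,a}=\psi_{\theta x,a}$. Using $\eta_2(\theta x)=-\eta_2(x)$ and the antiperiodic boundary condition,
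$$\mathcal A=\mathcal A_++\Theta\mathcal A_++\sum_x\Big[\sum_a\big(\bar\psi_{x,a}\,\Theta\bar\psi_{x,a}+\psi_{x,a}\,\Theta\psi_{x,a}\big)+g\,(\bar\psi_x\psi_x)\,\Theta(\bar\psi_x\psi_x)\Big]$$
Here $\mathcal A_+$ is the part of the action in $\Lambda_+$, and $x$ runs over the two boundary columns of $\Lambda_+$.

For polynomials $F,F'$ on $\Lambda_+$ of definite parity, $(F\,\Theta F)(F'\,\Theta F')=FF'\,\Theta(FF')$. Moreover $\int F\,\Theta F$ is the squared modulus of the top coefficient of $F$. Expanding the exponential of the last sum gives $\langle F\,\Theta F\rangle\ge0$.

iii) A translation, or the exchange of the two axes, changes $\eta$ only by a substitution $(\psi_x,\bar\psi_x)\to\pm(\psi_x,\bar\psi_x)$ with site dependent signs. Such a substitution fixes every $\bar\psi_{x,a}\psi_{x,a}$. Hence the chessboard estimate applies on the real commutative algebra generated by these elements. For any $Y'$,
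$$\Big|\int n_{Y'}\,e^{\mathcal A}\Big|\le e^{\|\mathcal A\|}\le e^{2\ell^2(2N+gN^2)}$$
By (i), each site that occurs in $Y$ contributes a factor of at most $g^{-N/2}e^{4N+2gN^2}$. Every other site contributes the factor one. ∎

# References

[AL] N. Andrei, J. H. Lowenstein, **Diagonalization of the chiral-invariant Gross–Neveu Hamiltonian**, Phys. Rev. Lett. 43 (1979) 1698.

[AS] M. Aizenman, B. Simon, **Local Ward identities and the decay of correlations in ferromagnets**, Commun. Math. Phys. 77 (1980) 137.

[DS] R. L. Dobrushin, S. B. Shlosman, **Absence of breakdown of continuous symmetry in two-dimensional models of statistical physics**, Commun. Math. Phys. 42 (1975) 31.

[FBJ] M. E. Fisher, M. N. Barber, D. Jasnow, **Helicity modulus, superfluidity, and scaling in isotropic systems**, Phys. Rev. A 8 (1973) 1111.

[FILS] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, **Phase transitions and reflection positivity I**, Commun. Math. Phys. 62 (1978) 1.

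[FKT] J. Feldman, H. Knörrer, E. Trubowitz, **Convergence of perturbation expansions in fermionic models, Part 1: Nonperturbative bounds**, arXiv:math-ph/0209045.

[FKTf] J. Feldman, H. Knörrer, E. Trubowitz, **A two dimensional Fermi liquid, Parts 1–3**, Commun. Math. Phys. 247 (2004).

[FMRS] J. Feldman, J. Magnen, V. Rivasseau, R. Sénéor, **A renormalizable field theory: the massive Gross–Neveu model in two dimensions**, Commun. Math. Phys. 103 (1986) 67.

[GK] K. Gawędzki, A. Kupiainen, **Gross–Neveu model through convergent perturbation expansions**, Commun. Math. Phys. 102 (1985) 1.

[GN] D. J. Gross, A. Neveu, **Dynamical symmetry breaking in asymptotically free field theories**, Phys. Rev. D 10 (1974) 3235.

[K] A. Kupiainen, **On the 1/n expansion**, Commun. Math. Phys. 73 (1980) 273.

[KMR] C. Kopper, J. Magnen, V. Rivasseau, **Mass generation in the large N Gross–Neveu model**, Commun. Math. Phys. 169 (1995) 121.

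[LE] A. Luther, V. J. Emery, **Backward scattering in the one-dimensional electron gas**, Phys. Rev. Lett. 33 (1974) 589.

[MS] O. McBryan, T. Spencer, **On the decay of correlations in SO(n)-symmetric ferromagnets**, Commun. Math. Phys. 53 (1977) 299.

[MW] N. D. Mermin, H. Wagner, **Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models**, Phys. Rev. Lett. 17 (1966) 1133.

[OS] K. Osterwalder, E. Seiler, **Gauge field theories on a lattice**, Ann. Phys. 110 (1978) 440.

[P] A. M. Polyakov, **Interaction of Goldstone particles in two dimensions**, Phys. Lett. B 59 (1975) 79.

[Pf] C.-E. Pfister, **On the symmetry of the Gibbs states in two dimensional lattice systems**, Commun. Math. Phys. 79 (1981) 181.

[SS] M. Salmhofer, E. Seiler, **Proof of chiral symmetry breaking in strongly coupled lattice gauge theory**, Commun. Math. Phys. 139 (1991) 395.

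[VW] C. Vafa, E. Witten, **Restrictions on symmetry breaking in vector-like gauge theories**, Nucl. Phys. B 234 (1984) 173.

[W] E. Witten, **Chiral symmetry, the 1/N expansion and the SU(N) Thirring model**, Nucl. Phys. B 145 (1978) 110.

# Notation

| Symbol | Description | Reference |
|---|---|---|
| $\mathcal A$ | fermionic action | Definition II.1 |
| $m(g)$ | lower bound on the generated mass | Theorem II.2 |
| $\Phi_e,\ \beta$ | spin interaction and its strength | Definition II.5.i |
| $\lvert Q\rvert,\ Q+d$ | width plus height, enlarged rectangle | Definition II.5.ii |
| $E_Q$ | expectation over the interior of $Q$ | Definition II.5.ii |
| $j_e$ | current on the edge $e$ | §II.3 |
| $K(L)$ | stiffness at scale $L$ | Definition III.1 |
| $B$ | $C\beta\log L$ | Lemma III.2 |
| $J_\sigma,\ D_\sigma$ | effective current, stiffness deficit | §III.2 |
| $\omega^h,\ \alpha^h$ | $h^{-1}\partial h$ and $\operatorname{Ad}(h^{-1})\alpha$ | §III.2 |
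| $\mathcal P(L,\kappa)$ | expansion property | Definition IV.1 |
| $M(u)$ | Dirac matrix in the auxiliary field | §V.1 |
| $\rho$ | density of the auxiliary field | Lemma A.1 |
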